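# The $L^p$ Dirichlet problem for Kolmogorov and parabolic operators above Lipschitz graphs: a complete characterization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=\operatorname{div}_x(A\nabla_x)+x\cdot\nabla_y-\partial_t$, where $A$ satisfies the Dahlberg–Kenig–Pipher $L^2$ Carleson condition, and let $\Omega$ be the domain above an intrinsic Lipschitz graph. Both may depend on all variables. We prove that the $L^p$ Dirichlet problem is solvable for some $p<\infty$ if and only if the $\beta$-numbers of the graph satisfy a Carleson condition, and if and only if the Kolmogorov measure is weak-$A_\infty$. An example shows that the measure need not be doubling. The proof also applies to parabolic operators, where it answers a question of Bortz, Ferris, Hidalgo-Palencia and Hofmann.

## 1. Introduction

### 1.1 Setting

Points of $\mathbb G=\mathbb R^m\times\mathbb R^m\times\mathbb R$ are written $z=(x,y,t)$, with $x=(x',x_m)$. The symbols $\nabla$ and $\operatorname{div}$ refer to $x$, and $\partial_m=\partial_{x_m}$. Put
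$$Y=x\cdot\nabla_y-\partial_t,\qquad L=\operatorname{div}A\nabla+Y,\qquad L^*=\operatorname{div}A\nabla-Y,$$
where $A(z)$ is measurable and symmetric, and $\kappa^{-1}I\le A\le\kappa I$. This class is invariant under the dilations $D_rz=(rx,r^3y,r^2t)$ and under left translations for the group law
$$(\tilde x,\tilde y,\tilde t)(x,y,t)=(\tilde x+x,\ \tilde y+y-t\tilde x,\ \tilde t+t).$$
We use the metric $d(z,\tilde z)=\|z^{-1}\tilde z\|$, where $\|z\|=\max\{|x|,|t|^{1/2},|y+tx/2|^{1/3}\}$. Its open balls are $B(z,r)$, and $B_r=B(0,r)$. With $n=4m+1$ we have $|B_r|=cr^{n+1}$.

As in [LN2], $\Omega=\{x_m>\psi(x',y,t)\}$, with boundary $\Sigma$, is a *Lipschitz domain* with constant $M$ if
$$|x_m|\le M\big(|x'|+|y|^{1/3}+|t|^{1/2}\big)\quad\text{whenever }(x,y,t)=q^{-1}\tilde q,\quad q,\tilde q\in\Sigma. \tag{1.1}$$
Let $\sigma$ be the measure $dx'\,dy\,dt$ on $\Sigma$, and let $\Delta(q,r)=\Sigma\cap B(q,r)$. Put
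$$\delta(z)=d(z,\Sigma),\qquad \rho(z)=x_m-\psi(x',y,t),\qquad \hat z=z-\rho(z)e_m\in\Sigma .$$
We write $u_f(z)=\int f\,d\omega^z$ for the bounded solution of $Lu=0$ with continuous boundary data $f$ (Lemma 2.2). The nontangential maximal function is $N_*u(q)=\sup\{|u(z)|:d(z,q)<2\rho(z)\}$.

For $q\in\Sigma$, let $A_{q,r}$ be the mean of $A$ over $\Omega\cap B(q,r)$, and define
$$\alpha(q,r)^2=r^{-n-1}\int_{\Omega\cap B(q,r)}|A-A_{q,r}|^2,\qquad 
\beta(q,r)^2=\min_{b,c}\ r^{-n-2}\int_{\Delta(q,r)}|x_m-b\cdot x'-c|^2\,d\sigma .$$
Call a function $\varepsilon(q,r)$ *Carleson* if
$$\int_0^R\int_{\Delta(q_0,R)}\varepsilon(q,r)^2\,d\sigma(q)\frac{dr}r\le CR^n\qquad(q_0\in\Sigma,\ R>0).$$
We say that $\Sigma$ is *regular* if $\beta$ is Carleson, and that $A$ is *DKP* if $\alpha$ is Carleson. In particular, $A$ is DKP if $(\delta|\nabla A|^2+\delta^3|YA|^2)\,dz$ is a Carleson measure (Remark 2.4).

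### 1.2 Previous results

For $A=I$, Nyström and Polidoro [NP] proved that $\omega$ is doubling, and Nyström [N1] proved $\omega\in A_\infty(\sigma)$ under a Carleson condition on $\psi$ that implies regularity. Litsgård and Nyström extended doubling to rough coefficients [LN2]. They extended the $A_\infty$ theorem to coefficients satisfying the gradient condition above [LN1].

All these theorems require $\psi$ and $A$ to be independent of $y_m$. Recently Nyström [N2] obtained boundary Harnack inequalities for $A=I$ when the dependence on $y_m$ is small. To my knowledge, no $A_\infty$-type theorem was known for general $y_m$-dependent graphs, and no necessary condition was known even for $A=I$.

For the heat equation above a $\mathrm{Lip}(1,1/2)$ graph, regularity means parabolic uniform rectifiability, or equivalently $D_t^{1/2}\psi\in\mathrm{BMO}$. Lewis and Murray [LM] showed that it suffices for $L^p$ solvability; see [HL, RN] for variable coefficients. Necessity was proved by Bortz, Hofmann, Martell and Nyström [BHMN].

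Bortz, Ferris, Hidalgo-Palencia and Hofmann [BFHH] extended necessity to coefficients satisfying a stronger, $L^1$, Carleson condition. For nonsymmetric $A$ they also assume solvability for the adjoint. They ask whether their results hold under the $L^2$ condition. The elliptic counterpart of that question was solved in [HMMTZ].

### 1.3 New results

**Theorem 1.** *Let $\Omega$ be a Lipschitz domain and let $A$ be DKP. The following are equivalent.*

**(a)** *$\Sigma$ is regular.*

**(b)** *(Weak-$A_\infty$.) There are $C,\theta>0$ such that*
$$\omega^z(F)\le C\big(\sigma(F)/r^n\big)^\theta\,\omega^z(\Delta(q,2r))$$
*for all $q\in\Sigma$, $r>0$, Borel sets $F\subset\Delta(q,r)$ and $z\in\Omega\setminus B(q,2r)$.*

**(c)** *For some $1<p<\infty$, $\|N_*u_f\|_{L^p(\sigma)}\le C\|f\|_{L^p(\sigma)}$ for all $f\in C_c(\Sigma)$.*

**(d)** *There are $C,\theta>0$ such that $\omega^z(F)\le C(\sigma(F)/\delta(z)^n)^\theta$ for all $z\in\Omega$ and Borel sets $F\subset\Sigma$.*

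*The constants in each statement depend only on those in any other, and on $m,\kappa,M$ and the DKP constant.*

There is no smallness assumption and no assumption on the dependence on $y_m$. In the $y_m$-independent case, (a)⇒(b) and the doubling theorem of [LN2] recover the main theorem of [LN1].

**Theorem 2.** *With the variable $y$ deleted and $n=m+1$, Theorem 1 holds for $\operatorname{div}A\nabla-\partial_t$ above any $\mathrm{Lip}(1,1/2)$ graph, for every real, bounded, uniformly elliptic DKP matrix $A$, symmetric or not.*

This answers the question of [BFHH] and removes their hypothesis on the adjoint.

**Theorem 3.** *Let $m=1$ and $A=1$. For a suitable $M_0$, the domain $\Omega=\{x>-M_0y_+^{1/3}\}$ is Lipschitz with regular boundary. For every pole $P\in\Omega$ with $y_P<0<t_P$, the measure $\omega^P$ fails to be doubling in every neighbourhood of the origin.*

These poles include the reference points used in [NP, LN1, LN2]. So the doubling and $A_\infty$ theorems of those papers are false for general $y_m$-dependent graphs, and "weak" cannot be dropped from (b).

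### 1.4 Method

For sufficiency, we build a weight $g\approx\delta$ that solves the adjoint equation up to the $x$-divergence of a Carleson term. We then test the equation for $\log u$ against $g$. This combines Moser's logarithm with integration by parts in the spirit of Kenig and Pipher [KP]. It gives a criterion of Bennewitz–Lewis type [BL] without using doubling.

For necessity, we avoid the second-derivative square function estimates of [BHMN, BFHH]. We treat the Green function as a solution of a one-phase free boundary problem and prove an excess decay estimate of De Giorgi type, with square-summable errors. A touching argument, in the tradition of [AC, LV], supplies the flat balls from which the decay starts.

## 2. Preliminaries

To *normalize* $B(q,r)$ means to apply $z\mapsto D_{1/r}(q^{-1}z)$. This preserves all hypotheses.

If $0\in\Sigma$, then $|\psi|\le M(|x'|+|y|^{1/3}+|t|^{1/2})$. Hence $\Omega$ and its complement contain fixed open dilation-invariant cones, and the projection of $\Delta(0,1)$ along $e_m$ contains a fixed box. It follows that
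$$\delta\le\rho\le C\delta\ \text{ in }\Omega,\qquad \sigma(\Delta(q,r))\approx r^n .$$
Also $dz=d\sigma(\hat z)\,d\rho$. The functions $\psi$ satisfying (1.1) and $\psi(0)=0$ form a compact family under locally uniform convergence.

Solutions and subsolutions are understood in the sense of distributions, with $u,\nabla u\in L^2_{loc}$. Averaging left translates is a mollification that commutes with $\nabla$ and $Y$. This justifies the chain rule and Caccioppoli's inequality.

We use the following known interior estimates. Their constants depend on $A$ only through $\kappa$. The versions for $L^*$ follow by the reflection $(y,t)\mapsto(-y,-t)$.

**(K1)** [GIMV, GM] Nonnegative subsolutions in $B_2$ satisfy $\sup_{B_1}u\le C\int_{B_2}u$. Solutions in $B_2$ satisfy $\|u\|_{C^\gamma(B_1)}\le C\sup_{B_2}|u|$ for some $\gamma>0$.

**(K2)** (The weak Harnack inequality [GM], iterated along a chain.) Let $K_\pm$ be compact sets with nonempty interior and $\max_{K_-}t<\min_{K_+}t$. There are $R,C$ such that $\operatorname{ess\,inf}_{K_-}u\le C\operatorname{ess\,inf}_{K_+}u$ for bounded nonnegative supersolutions in $B_R$.

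**(K3)** [AEP] Let $D$ be open and $P\in D$. Let $K$ be a compact subset of the interior of the set of points reachable from $P$, within $D$, by moving in the $x$-variables and forward along $Y$. Then $\sup_Ku\le Cu(P)$ for nonnegative solutions in $D$.

**Lemma 2.1.** *Let $q\in\Sigma$. Let $u\ge0$ be a bounded subsolution of $L$ or $L^*$ in $B(q,r)$ that vanishes a.e. off $\Omega$. Then, for some $\gamma>0$,*
$$\sup_{B(q,s)}u\le C(s/r)^\gamma\sup_{B(q,r)}u\qquad(s<r).$$

*Proof.* After normalization, the complement of $\Omega$ contains a fixed box in $\{-3\le t\le-2\}$. Apply (K2) to $\sup_{B_R}u-u$. This gives $\sup_{B_1}u\le(1-c)\sup_{B_R}u$, and we iterate. ∎

The lemma implies the *maximum principle*: if $v$ is a bounded continuous subsolution in an open set $D\subset\Omega$ and $\limsup v\le0$ on $\partial D$, then $v\le0$. Indeed, extend $(v-\epsilon)_+$ by zero and let $r\to\infty$.

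**Lemma 2.2.** *Every bounded continuous $f$ on $\Sigma$ has a unique bounded solution $u_f\in C(\overline\Omega)$. It is represented by probability measures $\omega^z$, and*
$$\omega^z(\Sigma\setminus\Delta(q,r))\le C\big(d(z,q)/r\big)^\gamma. \tag{2.1}$$
*For $P\in\Omega$ and $\mu=\omega^P$, there is a continuous $G\ge0$ on $\mathbb G\setminus\{P\}$ that vanishes off $\Omega$ and satisfies $\nabla G\in L^2_{loc}$ and $L^*G=\mu$ in $\mathbb G\setminus\{P\}$. For $q\in\Sigma$ and $r<\delta(P)/4$,*
$$\sup_{B(q,r)}G\le C_1r^{1-n}\mu(B(q,C_1r)). \tag{2.2}$$

*Proof.* This is essentially known (cf. [LN2]); we recall a construction. Uniqueness is the maximum principle. Once existence is known, (2.1) follows from Lemma 2.1.

First let $A$ be smooth on $\mathbb G$ with bounded derivatives. Let $Z_s$ be the diffusion generated by $L$, and let $T$ be its entrance time into $\mathbb G\setminus\overline\Omega$. If $Z_0=q\in\Sigma$, then $D_{1/\sqrt s}(q^{-1}Z_s)$ converges in law, as $s\to0$, to a nondegenerate Gaussian on $\{t=-1\}$. The exterior cone and Blumenthal's law give $T=0$ a.s. Thus all boundary points are regular, $T$ is a.s. the exit time from $\Omega$, and $u_f(z)=\mathbb E_z[f(Z_T);T<\infty]$. Taking $f=1$ gives $T<\infty$ a.s.

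Let $G$ be the occupation measure up to time $T$, starting from $P$. Dynkin's formula gives $L^*G=\mu$ off $P$. Take a smooth bounded $V\ge0$ that is positive exactly off $\overline\Omega$. The occupation measures $G_j$ of the process killed at rate $jV$ decrease to $G$. Off $P$ they are smooth, by Hörmander's theorem, and $L^*G_j=jVG_j\ge0$.

The process spends time at most $2r^2$ in a ball of radius $r$. So (K1), Caccioppoli's inequality and Lemma 2.1 give the stated regularity of $G$. By (2.1), a path that reaches $\overline B(q,2r)$ before time $T$ exits in $\Delta(q,Cr)$ with probability at least $1/2$. Hence $\int_{B(q,2r)}G\le Cr^2\mu(B(q,Cr))$, and (K1) gives (2.2).

For measurable $A$, extend by $I$ and mollify. The functions $u_f$ and $G$ are locally equicontinuous by (K1), (2.1) and Lemma 2.1, and their gradients are locally bounded in $L^2$. All assertions pass to the limit. ∎

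By a monotone class argument, $z\mapsto\omega^z(F)$ is a solution for every Borel set $F$.

For functions on $\Sigma$ define
$$[f]^2=\sup_{s>0}\ s^{-n-1}\iint_{d(q,q')<s}|f(q)-f(q')|^2\,d\sigma\,d\sigma .$$
If $f$ is supported in a ball of radius $r$, taking $s=Cr$ gives $\|f\|_{L^2(\sigma)}^2\le Cr[f]^2$.

**Lemma 2.3.** *Suppose $f,\nabla f,F,F_0\in L^2_{loc}(\Omega)$ and $Yf=\operatorname{div}F+F_0$. Put $\mathcal D=|\nabla f|^2+|F|^2+\delta^2F_0^2$. For $q\in\Sigma$ and $r>0$ there is a constant $c$ such that*
$$\int_{\Omega\cap B(q,r)}|f-c|^2\le C\int_{\Omega\cap B(q,Cr)}\delta^2\mathcal D,\qquad \int_{\Delta(q,r)}|f-c|^2d\sigma\le Cr\int_{\Omega\cap B(q,Cr)}\mathcal D. \tag{2.3}$$
*Traces are taken along lines parallel to $e_m$. Moreover,*
$$[f]^2\le C\int_\Omega\mathcal D. \tag{2.4}$$
*If $F_0=0$, then for all $z\in\overline\Omega$,*
$$\inf_c\int_{\Omega\cap B(z,r)}|f-c|^2\le Cr^2\int_{\Omega\cap B(z,Cr)}\mathcal D. \tag{2.5}$$
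*In (2.3) and (2.5) the equation is needed only in the larger ball.*

*Proof.* On a fixed box $\mathcal X\times\mathcal U\subset\mathbb R^m_x\times\mathbb R^{m+1}_{y,t}$ we argue as in [AAMN]. Let $\bar f(y,t)$ be the mean of $f$ in $x$, so that $\|f-\bar f\|_2\le C\|\nabla f\|_2$. Test
$$Y\bar f=\operatorname{div}F+F_0-Y(f-\bar f)$$
in $x$ against functions in $C_c^\infty(\mathcal X)$ dual to $1,x_1,\dots,x_m$. This bounds $\nabla_{y,t}\bar f$ in $H^{-1}(\mathcal U)$. Nečas' inequality $\inf_c\|\bar f-c\|_2\le C\|\nabla_{y,t}\bar f\|_{H^{-1}}$ gives
$$\|f-c\|_2\le C\big(\|\nabla f\|_2+\|F\|_2+\|F_0\|_2\big)\quad\text{on the box}.$$

Normalize $B(q,r)$ and use the box $\{|x'|<1,\ \Lambda<x_m<\Lambda+1,\ |y|<2,\ |t|<1\}$, with $\Lambda=\Lambda(M)$ so large that $\rho\ge1$ on it. On each vertical segment from $\Sigma$ to the top of the box, apply to $h=f-c$ the inequalities
$$\int_0^bh^2\le C\int_0^bs^2h'^2+C\int_{b-1}^bh^2,\qquad h(0)^2\le C\int_0^bh'^2+C\int_{b-1}^bh^2 .$$
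This proves (2.3). Summing its second estimate over a cover of $\Sigma$ by balls of radius $2s$ gives (2.4). Estimate (2.5) follows from the box estimate if $\delta(z)\ge2r$, and from (2.3) otherwise. ∎

**Remark 2.4.** Suppose $A=A_1+A_2$ and
$$d\nu=\big(\delta|\nabla A_1|^2+\delta^3|YA_1|^2+\delta^{-1}|A_2|^2\big)dz$$
satisfies $\nu(\Omega\cap B(q,r))\le Cr^n$. By (2.3), $\alpha(q,r)^2\le Cr^{-n-1}\int_{\Omega\cap B(q,Cr)}\delta\,d\nu$. Fubini's theorem shows that $A$ is DKP. After mollification on Whitney balls, this also covers the $L^2$ Carleson condition on the oscillation of $A$.

## 3. Regularity implies solvability

In §3.1 and §3.2, $\Sigma$ is regular and $A$ is DKP. For a matrix field $S$ write $(\operatorname{Div}S)_i=\sum_j\partial_{x_j}S_{ij}$.

### 3.1 An approximate adjoint solution

**Lemma 3.1.** *There are smooth functions $g,h\approx\rho$ and a smooth antisymmetric matrix field $S$ on $\Omega$ such that $\partial_mh>0$, $|\nabla h|\le C$, $|S|\le C\rho$, and*
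$$A\nabla g=e_m+\operatorname{Div}S+R,\qquad Yg=\partial_mR_0. \tag{3.1}$$
*The error $\mathcal E=|R|+|R_0|+\rho|Yh|$ satisfies $\int_{\Omega\cap B(q,r)}\mathcal E^2/\rho\le Cr^n$ for all $q\in\Sigma$ and $r>0$.*

*Proof.* **Models.** Given $(q,r)$, let $\ell=x_m-b\cdot x'-c$ be the minimizer defining $\beta(q,r)$. After normalization the projection of $\Delta(q,r)$ contains a fixed box, so $|\nabla\ell|\le C$ and $|\ell(q)|\le Cr$. Put
$$a=(A_{q,r}\nabla\ell\cdot\nabla\ell)^{-1}\approx1,\qquad \xi=aA_{q,r}\nabla\ell,\qquad \Pi=\xi\otimes e_m-e_m\otimes\xi .$$
Since $\xi\cdot\nabla\ell=e_m\cdot\nabla\ell=1$, we have $\Pi\nabla\ell=\xi-e_m$. That is,
$$A_{q,r}\nabla(a\ell)=e_m+\operatorname{Div}(\ell\,\Pi). \tag{3.2}$$

**Partition of unity.** Let $X$ denote any product of the left-invariant fields $\partial_{x_i},Y,\partial_{y_i}$. Give these fields the weights $1,2,3$, and let $|X|$ be the total weight.

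Fix a large $K$. For $j\in\mathbb Z$ let $r_j=K^{-j}$, and let $\{q_{ji}\}_i$ be a maximal $r_j$-separated subset of $\Sigma$. Take a bump function $\phi(x',y,t)\ge0$ equal to $1$ on the projection of $B_1$. Divide the functions $\phi(D_{1/r_j}(q_{ji}^{-1}z))$ by their sum over $i$. This gives a partition of unity $\{\phi_{ji}\}_i$ that is independent of $x_m$, with $d(\hat z,q_{ji})\le Cr_j$ on the support of $\phi_{ji}$.

Let $\tilde\delta\approx\delta$ be a Whitney regularized distance, so that $|X\tilde\delta|\le C_X\delta^{1-|X|}$. Choose $0\le\chi\in C_c^\infty((1,3))$ with $\sum_j\chi(\cdot+j)=1$. For $\iota=(j,i)$ put
$$\Phi_\iota=\chi(j+\log_K\tilde\delta)\,\phi_{ji}.$$
Then $\sum\Phi_\iota=1$, the overlap is bounded independently of $K$, and $|X\Phi_\iota|\le C_{K,X}\rho^{-|X|}$.

Let $\ell_\iota,a_\iota,\Pi_\iota$ be the model at $(q_{ji},r_j)$. On the support of $\Phi_\iota$ we have, with $C$ independent of $K$,
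$$\rho|\partial_m\Phi_\iota|+\rho^2|\partial_m^2\Phi_\iota|\le \frac C{\log K},\qquad |\ell_\iota-\rho|=|\ell_\iota(\hat z)|\le \frac{C\rho}K. \tag{3.3}$$

**Construction.** Set
$$h=\sum\Phi_\iota\ell_\iota,\qquad S=\sum\Phi_\iota\ell_\iota\Pi_\iota,\qquad \Psi=\tfrac16\sum\Phi_\iota a_\iota\ell_\iota^3,\qquad g=\partial_m^2\Psi .$$
By (3.3), $g=\sum\Phi_\iota a_\iota\ell_\iota+O(\rho/\log K)$ and $\partial_mh=1+O(1/\log K)$. Fix $K$ so large that $g,h\approx\rho$ and $\partial_mh>0$.

Define $R$ by (3.1). Since $[\partial_m,Y]=\partial_{y_m}$, the second identity in (3.1) holds with
$$R_0=\partial_mY\Psi-2\partial_{y_m}\Psi .$$

**Error.** Fix $z\in\Omega$. Let $\ell,a,\Pi$ be the model at $(\hat z,\rho(z))$, and put $\varepsilon=(\alpha+\beta)(\hat z,\rho(z))$. If $z\in\operatorname{supp}\Phi_\iota$ and $K$ is large, then $B(q_{ji},r_j)\subset B(\hat z,\rho(z))$, and the two radii are comparable. Since $\ell_\iota-\ell$ is an affine function of $x'$ alone, we get, at $z$,
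$$\rho^{-1}|\ell_\iota-\ell|+|\nabla\ell_\iota-\nabla\ell|+|a_\iota-a|+|\Pi_\iota-\Pi|\le C\varepsilon .$$
Because $\sum\Phi_\iota=1$, it follows that, at $z$,
$$|X(h-\ell)|+|X(S-\ell\Pi)|+\rho^{-2}|X(\Psi-a\ell^3/6)|\le C_X\varepsilon\rho^{1-|X|}.$$
The fields $Y$ and $\partial_{y_m}$ annihilate functions of $x$. Together with (3.2), this gives
$$\mathcal E(z)\le C(\alpha+\beta)(\hat z,\rho(z))+C|A(z)-A_{\hat z,\rho(z)}| .$$

The first term satisfies the required bound by hypothesis. The square of the second has integral at most $Cr^{n+1}\alpha(q,3r)^2$ over the set $\{\hat z\in\Delta(q,r),\ r<\rho<2r\}$. Integrating this against $r^{-n-2}d\sigma(q)\,dr$ completes the proof. ∎

### 3.2 A logarithmic estimate

**Proposition 3.2.** *There are $C_0,\eta_0,c_0>0$ with the following property. Let $P\in\Omega$ and $\Delta_P=\Sigma\cap B(P,C_0\delta(P))$. If $E\subset\Sigma$ is Borel and $\sigma(\Delta_P\setminus E)\le\eta_0\delta(P)^n$, then $\omega^P(E)\ge c_0$.*

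*Proof.* **Step 1: an accessible ball.** Normalize so that $\hat P=0$ and $P=e_m$. For large $\Lambda=\Lambda(M)$, the $Y$-trajectories $s\mapsto(\xi,s\xi,-s)$, $0\le s\le2$, lie in $\Omega$ whenever $|\xi-\Lambda e_m|<1$. The $x$-slices of $\Omega$ are connected. So every point of $\Omega$ with $(y,t)$ in the open set
$$U=\{(s\xi,-s):|\xi-\Lambda e_m|<1,\ 1<s<2\}$$
is reachable from $P$.

Choose a surface ball $\Delta'$ of fixed small radius whose $(y,t)$-projection lies in a fixed compact subset of $U$. Choose $C_0$ so that $\Delta'\subset\Delta_P$. Then nonnegative solutions satisfy
$$u(z)\le C_su(P)\qquad\text{if }\hat z\in\Delta',\quad s\le\rho(z)\le1. \tag{3.4}$$
The constant is uniform in the domain. Otherwise, take convergent sequences of domains and points along which it blows up. Applying (K3) in a fixed neighbourhood of a connecting path in the limit domain gives a contradiction.

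**Step 2: the estimate.** Renormalize so that $\Delta'=\Delta(0,1)$. Fix a bump function $0\le\zeta(x',y,t)\le1$ supported in the projection of $\Delta'$, with $\int\zeta^2d\sigma\approx1$.

Let $u\in C(\overline\Omega)$ be a solution bounded between two positive constants, and let $w=\log u$. We claim that, for all large $T$,
$$\int\zeta^2w\,d\sigma\le w(P)\int\zeta^2d\sigma+C_T+CT^{-1/2}\|w\|_\infty. \tag{3.5}$$

Let $T'>2T$. Let $\chi$ equal $1$ on $[-T',-2T]$, vanish outside $[-T'-T,-T]$, and be linear on the two remaining intervals. Put $\Xi=\zeta\,\chi(\log h)$, and let $\mathcal L$ be the union of the two transition layers in $\operatorname{supp}\Xi$. Then $\int_{\mathcal L}\rho^{-1}\le CT$, so Cauchy–Schwarz gives $\int_{\mathcal L}\mathcal E/\rho\le CT^{1/2}$.

On $\operatorname{supp}\Xi$ we have $\rho\le Ce^{-T}$ and
$$|\partial_m\Xi|\le\frac{C1_{\mathcal L}}{T\rho},\qquad|\nabla\Xi|\le C+\frac{C1_{\mathcal L}}{T\rho},\qquad |Y\Xi|\le C+\frac{C\mathcal E1_{\mathcal L}}{T\rho^2}.$$
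Consequently,
$$\int\rho|\nabla\Xi|^2\le C,\qquad \int\big(g|Y\Xi^2|+|R_0||\partial_m\Xi^2|\big)\le CT^{-1/2}. \tag{3.6}$$

Test $Lw=-A\nabla w\cdot\nabla w$ against $g\Xi^2$. Use (3.1) and the fact that $\operatorname{Div}(\Xi^2S)$ is divergence free. The result is
$$\begin{aligned}\int g\Xi^2A\nabla w\cdot\nabla w+\int w\,\partial_m\Xi^2={}&\int\nabla w\cdot\big(\Xi^2(R-R_0e_m)+(gA-S)\nabla\Xi^2\big)\\&+\int w\big(gY\Xi^2-R_0\partial_m\Xi^2\big).\end{aligned}$$
By Young's inequality, the first integral on the right is at most the first integral on the left plus $C\int(\Xi^2\mathcal E^2/\rho+\rho|\nabla\Xi|^2)$. Lemma 3.1 and (3.6) now give
$$\int w\,\partial_m\Xi^2\le C+CT^{-1/2}\|w\|_\infty .$$

On each vertical line, $\partial_m\Xi^2$ is nonnegative with integral $\zeta^2$ in the lower layer. It is nonpositive with integral $-\zeta^2$ in the upper layer, where $w\le w(P)+C_T$ by (3.4). Letting $T'\to\infty$ proves (3.5).

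**Step 3: conclusion.** By outer regularity we may assume that $E$ is open. Choose a continuous $f$ with $0\le f\le1_E$ and $\sigma(\Delta'\cap\{f<1\})\le C\eta_0$. Apply (3.5) to $u=s+(1-s)u_f$, where $0<s<1$. Then
$$\log u(P)\ge-C(\eta_0+T^{-1/2})|\log s|-C_T .$$
Fix $\eta_0$ and $T$ so that the coefficient of $|\log s|$ has size at most $1/2$. We obtain $s+\omega^P(E)\ge u(P)\ge c\sqrt s$. Now take $s$ small. ∎

### 3.3 Proof that (a) implies (b) and (c), and that each implies (d)

Assume (a). Let $F\subset\Sigma$ be open with finite measure, and put
$$\mathfrak m(z)=\sup_{r>0}r^{-n}\sigma(F\cap B(z,r)),\qquad F_s=\{q\in\Sigma:\mathfrak m(q)>s\}.$$
The function $\mathfrak m$ is lower semicontinuous on $\overline\Omega$. For $z\in\Omega$ only radii $r\ge\delta(z)$ matter, so
$$\mathfrak m(z)\le\big(1+d(z,z')/\delta(z)\big)^n\,\mathfrak m(z')\qquad(z'\in\overline\Omega). \tag{3.7}$$
In particular $\mathfrak m$ is continuous in $\Omega$.

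Suppose $\mathfrak m(z)=s>0$, and let $K$ be large. By (3.7), $\Delta_z\subset F_{s/K}$. At points of $\Delta_z$, radii $r\ge\delta(z)$ contribute at most $Cs$ to $\mathfrak m$. The weak $(1,1)$ inequality, applied to the smaller radii, gives
$$\sigma(\Delta_z\cap F_{Ks})\le \frac C{Ks}\,\sigma\big(F\cap B(z,(C_0+1)\delta(z))\big)\le \frac CK\,\delta(z)^n .$$
For a fixed large $K$, Proposition 3.2 yields $\omega^z(F_{s/K}\setminus F_{Ks})\ge c_0$.

Let $F'\subset F_{Ks}$ be compact. The closure of $D=\{z\in\Omega:\mathfrak m(z)<s\}$ misses $F'$, so $\omega^z(F')\to0$ at $\partial D\cap\Sigma$. On $\partial D\cap\Omega$ we have $\mathfrak m=s$. The maximum principle gives $c_0\omega^z(F')\le\omega^z(F_{s/K}\setminus F_{Ks})$ in $D$. Therefore
$$\omega^z(F_{Ks})\le(1+c_0)^{-1}\omega^z(F_{s/K})\qquad\text{if }\mathfrak m(z)\le s .$$
Since $F$ is open, $F\subset F_c$ for a fixed $c>0$. Iteration gives $\theta>0$ such that
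$$\omega^z(F)\le Cs^\theta\omega^z(F_s)\qquad\text{if }\mathfrak m(z)\le s\le c. \tag{3.8}$$

If $F\subset\Delta(q,r)$, then $\mathfrak m\le s:=\sigma(F)/r^n$ outside $B(q,2r)$, so $F_s\subset\Delta(q,2r)$. Thus (3.8) gives (b) for open sets, the case $s>c$ being trivial. Outer regularity gives (b) for Borel sets.

Estimate (3.8) also gives $\omega^z(F)\le C\mathfrak m(z)^\theta$. Apply this to $F=\{|f|>s\}$. Let $a=2/\theta$, and let $\mathcal M$ be the Hardy–Littlewood maximal operator on $\Sigma$. By (3.7),
$$N_*u_f(q)\le C\int_0^\infty\min\big\{1,\ s^{-a}\mathcal M(|f|^a)(q)\big\}^\theta ds\le C\,\mathcal M(|f|^a)(q)^{1/a}.$$
So (c) holds for $p>\max(a,1)$.

If (b) holds, cover $\Sigma$ by surface balls of radius $\delta(z)/2$ whose doubles have bounded overlap, and sum. This gives (d). If (c) holds, note that $|u_f(z)|\le N_*u_f$ on $\Delta(\hat z,\rho(z))$. Hence $|u_f(z)|\le C\delta(z)^{-n/p}\|f\|_p$, which gives (d) with $\theta=1/p$. ∎

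## 4. Solvability implies regularity

### 4.1 The linearized problem

**Lemma 4.1.** *Let $H=\{x\cdot e>0\}$ for a unit vector $e$, and let $A_*$ be a constant matrix with positive definite symmetric part. Suppose $V,\nabla V\in L^2(H\cap B_R)$ and*
$$\int_H(A_*\nabla V\cdot\nabla\varphi-VY\varphi)=0\qquad\text{for all }\varphi\in C_c^\infty(B_R).$$
*Then $\|V\|_{C^2(H\cap B_r)}\le C\|V\|_{L^2(H\cap B_R)}$ for $r<R$. The constant depends only on $m,r,R$ and the bounds for $A_*$.*

*Proof.* Rotate $x$ and $y$ simultaneously so that $e=e_m$. Left translations by the subgroup $\partial H$ preserve the problem. By averaging such translates, we may assume that all $(x',y,t)$-derivatives of $V$ and $\nabla V$ are square integrable. Since $Y$ is tangent to $\partial H$, testing with $\zeta^2V$ gives Caccioppoli's inequality up to the boundary.

Let $g_s\in\partial H$ be a one-parameter group whose left action is generated by $\partial_t$, by some $\partial_{y_i}$, or by $\partial_{x_i}-t\partial_{y_i}$ with $i<m$. On bounded sets, $d(z,g_sz)\le C|s|^{1/3}$. Cover by balls of this radius, and use (2.5) and Caccioppoli's inequality. For $r_1<r_2<R$ and small $s$,
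$$\|V(g_s\,\cdot)-V\|_{L^2(H\cap B_{r_1})}\le C|s|^{1/3}\|V\|_{L^2(H\cap B_{r_2})}.$$

Differences of solutions are solutions. Hence the fourth differences of $s\mapsto V(g_s\,\cdot)$ are $O(|s|^{4/3})\|V\|_2$ in $L^2$ on a smaller ball. As $4/3>1$, the finite difference characterization of Hölder spaces bounds the first derivative in $s$ by $C\|V\|_2$.

That derivative is again a solution, so iteration bounds all $(x',y,t)$-derivatives of $V$ and $\nabla V$. The equation bounds the remaining derivatives. Sobolev embedding finishes the proof. ∎

### 4.2 Configurations and excess

Fix $\lambda=\lambda(M)\le1/8$ such that $\hat z\in B_{1/2}$ whenever $0\in\Sigma$ and $z\in B_{4\lambda}$. Fix $N\ge1$.

A *configuration* consists of a Lipschitz domain with $0\in\Sigma$, a matrix $A$, a measure $\mu\ge0$ on $\Sigma$, and a continuous function $G$ on $B_1$, such that:

- $0\le G\le N$, $G=0$ off $\Omega$, and $\nabla G\in L^2_{loc}(B_1)$;
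- $L^*G=\mu$ in $B_1$, and $\mu(B_\lambda)\ge1/N$;
- (2.2) holds whenever $q\in\Sigma$ and $B(q,C_1r)\subset B_1$.

The configuration is *$\eta$-balanced* if $\alpha(0,1)\le\eta$ and
$$\Big|\int f\,d\mu\Big|\le\eta[f]+\eta^2\operatorname{Lip}f \tag{4.1}$$
for every $d$-Lipschitz $f$ on $\Sigma$ that is supported in $B_1$ and has $\int f\,d\sigma=0$.

The *excess* is defined by
$$e(q,r)^2=\min_\ell\Big(r^{-n-3}\int_{\Omega\cap B(q,r)}|G-\ell|^2+r^{-n-2}\int_{\Delta(q,r)}\ell^2\,d\sigma\Big),$$
where $\ell$ ranges over all affine functions of $x$. It is unchanged by normalizing a ball of radius $r$, provided $G$ is divided by $r$. In §§4.2–4.4, constants depend only on $m,\kappa,M,N$.

**Lemma 4.2.** *If $e(0,1)$ is small enough, its minimizer satisfies $|\ell(0)|+|\nabla\ell|\le C$ and $\partial_m\ell\ge c>0$. In all cases, $\beta(0,1)\le Ce(0,1)\le C'$.*

*Proof.* Caccioppoli's inequality gives $1/N\le\mu(B_\lambda)\le C\|G\|_{L^2(B_1)}$. So $\|G\|_2\approx1$, and $|\ell(0)|+|\nabla\ell|\approx1$ when the excess is small.

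The function $\ell-x_m\partial_m\ell$ is affine in $x'$, and its norm in $L^2(\Delta(0,1))$ is at most $e(0,1)+C|\partial_m\ell|$. Hence $|\partial_m\ell|\ge c$. If $\partial_m\ell$ were negative, then $G-\ell\ge c\rho-|\ell(\hat z)|$ in $\Omega$, contradicting the smallness of the excess.

For the last assertion, use $\ell/\partial_m\ell$ in the definition of $\beta$ if the excess is small, and use $\beta\le C$ otherwise. The competitor $\ell=0$ bounds the excess. ∎

### 4.3 Excess decay

**Lemma 4.3.** *There are $\epsilon_0>0$ and $\tau\in(0,\lambda)$, a power of $1/2$, with the following property. Let $0<\epsilon\le\epsilon_0$. If a configuration is $\epsilon_0\epsilon$-balanced and $e(0,1)\le\epsilon$, then*
$$e(q,\tau)\le\epsilon/2\qquad\text{for all }q\in\Delta(0,\lambda).$$

*Proof.* **Step 1: the equation for $G-\ell$.** Let $\ell$ be the minimizer and let $A_0=A_{0,1}$. Put
$$\xi=A_0\nabla\ell,\qquad k=\frac{\xi\cdot\nabla\ell}{\partial_m\ell}\approx1,\qquad \Pi=\frac{e_m\otimes\xi-\xi\otimes e_m}{\partial_m\ell}.$$
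Then $(A_0+\Pi)\nabla\ell=ke_m$. Adding the constant antisymmetric matrix $\Pi$ to $A$ does not change the equation $L^*G=\mu$.

Put $\nu=\mu-k\sigma$. In $\Omega$ put $v=G-\ell$ and
$$J=(A+\Pi)\nabla G-ke_m=(A+\Pi)\nabla v+(A-A_0)\nabla\ell .$$
Since $\int_\Omega\partial_m\varphi=-\int\varphi\,d\sigma$, every $\varphi\in C_c^\infty(B_{4\lambda})$ satisfies
$$\int_\Omega J\cdot\nabla\varphi=\int_\Omega GY\varphi-\int\varphi\,d\nu. \tag{4.2}$$
In particular, $Yv=\operatorname{div}J$ in $\Omega\cap B_{4\lambda}$.

We have $\int\ell_+Y\varphi=0$. On the vertical line through $q\in\Sigma$, the sets $\Omega$ and $\{\ell>0\}$ differ by a segment of length at most $C|\ell(q)|$, and $|\ell|\le|\ell(q)|$ on that segment. Therefore
$$\Big|\int_\Omega\ell\,Y\varphi\Big|\le C\epsilon^2\|Y\varphi\|_\infty. \tag{4.3}$$

**Step 2: a Caccioppoli inequality.** Fix $\zeta\in C_c^\infty(B_{4\lambda})$ with $\zeta=1$ on $B_{3\lambda}$, and let $I=\|\zeta\nabla v\|_{L^2(\Omega)}$. We show that $I\le C\epsilon$.

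Test the equation for $G$ with $\zeta^2(G-s)_+$, which has compact support in $\Omega$, and let $s\downarrow0$. As $\int\partial_m(\zeta^2G)=0$, we obtain
$$\int_\Omega J\cdot\nabla(\zeta^2G)=\tfrac12\int_\Omega G^2Y\zeta^2 .$$
Subtract (4.2) with $\varphi=\zeta^2\ell$. This gives
$$\int_\Omega J\cdot\nabla(\zeta^2v)=\tfrac12\int_\Omega v^2Y\zeta^2-\tfrac12\int_\Omega\ell\,Y(\zeta^2\ell)+\int\zeta^2\ell\,d\nu. \tag{4.4}$$
The left side is at least $cI^2-C\epsilon(I+\epsilon)$. By (4.3), the first two terms on the right are $O(\epsilon^2)$.

To estimate the last term, first take $\varphi=\zeta^2$ in (4.2) and (4.3):
$$\Big|\int\zeta^2d\nu\Big|\le C(I+\epsilon). \tag{4.5}$$
Next, in $\Omega$,
$$Y(\zeta^2v)=\operatorname{div}(\zeta^2J)+vY\zeta^2-J\cdot\nabla\zeta^2 .$$
The trace of $\zeta^2v$ is $-\zeta^2\ell$, so (2.4) gives $[\zeta^2\ell]\le C(I+\epsilon)$.

On $\Sigma$ write $\zeta^2\ell=f+a\zeta^2$ with $\int f\,d\sigma=0$. Then $|a|\le C\epsilon$, $[f]\le C(I+\epsilon)$ and $\operatorname{Lip}f\le C$. By (4.1) and (4.5),
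$$\Big|\int\zeta^2\ell\,d\nu\Big|\le\Big|\int f\,d\mu\Big|+|a|\Big|\int\zeta^2d\nu\Big|\le C\epsilon(I+\epsilon).$$
Thus (4.4) gives $I^2\le C\epsilon(I+\epsilon)$, and so $I\le C\epsilon$.

**Step 3: linearization.** Fix $\tau<\lambda$, and suppose that no $\epsilon_0$ works. Then there are $\epsilon_j\le1/j$ and $(\epsilon_j/j)$-balanced configurations with
$$e_j(0,1)\le\epsilon_j,\qquad e_j(q_j,\tau)>\epsilon_j/2\quad\text{for some }q_j\in\Sigma_j\cap B_\lambda .$$
Pass to a subsequence along which $\psi_j$ converges and $\ell_j,\ k_j,\ q_j,\ A_{0,j}+\Pi_j$ converge to $\ell,\ k,\ q,\ A_*$. Since $\epsilon_j\to0$, the limit domain coincides with $H=\{\ell>0\}$ in $B_{4\lambda}$, and $\ell(0)=0$.

Let $V_j=v_j/\epsilon_j$. By Step 2, $V_j$, $\nabla V_j$ and $J_j/\epsilon_j$ are bounded in $L^2(\Omega_j\cap B_{3\lambda})$. Extended by zero, they converge weakly along a subsequence to $V1_H$, $\nabla V1_H$ and $A_*\nabla V1_H$, for some $V$. Here we used $\alpha_j(0,1)/\epsilon_j\to0$. By (2.5), $V_j\to V$ strongly in $L^2_{loc}(H\cap B_{3\lambda})$.

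Integration along vertical lines gives, on compact subsets of $B_{3\lambda}$,
$$\int|V_j(q'+se_m)-V_j(q')|^2\,d\sigma_j(q')\le Cs .$$
So the convergence is strong up to the boundary, and the traces converge in $L^2_{loc}(dx'\,dy\,dt)$.

Given $\varphi\in C_c^\infty(B_{3\lambda})$, subtract a multiple of $\zeta^2$ to make its $\sigma_j$-mean zero. By (4.1) and (4.5), along a subsequence,
$$\epsilon_j^{-1}\int\varphi\,d\nu_j\to k'\int_{\partial H}\varphi\,d\sigma,$$
where $k'$ is independent of $\varphi$ and $|k'|\le C$. Dividing (4.2) by $\epsilon_j$ and using (4.3), we get
$$\int_H(A_*\nabla V\cdot\nabla\varphi-VY\varphi)=-k'\int_{\partial H}\varphi\,d\sigma .$$
The function $\ell$ satisfies the same identity with $k$ in place of $k'$. So Lemma 4.1 applies to $V-(k'/k)\ell$.

By Taylor's formula there is an affine function $\ell'(x)$ with $|V-\ell'|\le C\,d(\cdot,q)^2$ on $\overline H\cap B_{2\lambda}$. Use $\ell_j+\epsilon_j\ell'$ as a competitor. We have $G_j-\ell_j-\epsilon_j\ell'=\epsilon_j(V_j-\ell')$ on $\overline{\Omega_j}$, and $G_j=0$ on $\Sigma_j$. Hence
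$$\limsup_j\ e_j(q_j,\tau)/\epsilon_j\le C_*\tau,$$
with $C_*$ independent of $\tau$ and of the sequence. This is a contradiction if $C_*\tau<1/2$. ∎

### 4.4 Existence of flat balls

**Lemma 4.4.** *For all $\epsilon>0$ and $0<s<1/2$ there is $\eta>0$ with the following property. In every $\eta$-balanced configuration, $e(q,r)\le\epsilon$ for some $q\in\Delta(0,s)$ and some $r\in[\eta,s]$.*

*Proof.* Suppose this fails along a sequence $\eta_j\to0$. By (K1) and Lemma 2.1, a subsequence of $(\psi_j,G_j)$ converges locally uniformly to some $(\psi,G)$. We may also assume that $\mu_j$ converges weakly in $B_1$, and that the means of $A_j$ converge to a constant matrix $A_0$.

By (4.1), the limit measure is $k\sigma$ for a constant $k$. We have $k>0$ because $\mu_j(B_\lambda)\ge1/N$. Together with (2.2), this gives, near the origin,
$$\operatorname{div}A_0\nabla G-YG=k\sigma,\qquad 0\le G\le C\rho_+. \tag{4.6}$$

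Under locally uniform convergence of $(\psi_j,G_j)$, with $q_j\to q$, we have
$$\limsup_j e_j(q_j,r/2)\le Ce(q,r). \tag{4.7}$$
So it suffices to find arbitrarily small balls near $0$ on which the limit has arbitrarily small excess.

Write $w=(x',y,t)$. For large $K$, the function $\psi(w)+K|w|^2$ has a local minimum as close to $0$ as we wish. Let $q_*$ be the corresponding point of $\Sigma$. Near $q_*$ we have $\Omega\subset\{\Phi>0\}$, where $\Phi$ is smooth, $\Phi(q_*)=0$ and $\partial_m\Phi=1$.

Call $(\Omega',G')$ a *tangent* if it is a locally uniform limit of normalizations of $(\Omega,G/r_i)$ on balls $B(q_i,r_i)$, where $q_i\in\Sigma$, $q_i\to q_*$ and $r_i\to0$. By (4.6) and (K1), every such sequence has a convergent subsequence, and tangents satisfy (4.6) on all of $\mathbb G$. The set of tangents is closed under limits and under normalization on boundary balls. By (4.7), it suffices to find a tangent with zero excess on some ball.

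Taking $q_i=q_*$ gives a tangent with $\Omega'\subset\{\ell>0\}$, where $\ell(x)=\nabla\Phi(q_*)\cdot x$. In $\Omega'$ we have $\rho\le\ell$. Since $k>0$, the function $G'$ is not identically zero. Hence
$$a=\sup_{\Omega'}G'/\ell\in(0,\infty).$$
Choose $z_i$ with $G'(z_i)/\ell(z_i)\to a$. By (4.6), $\rho(z_i)\approx\ell(z_i)$. Normalize $B(\hat z_i,\rho(z_i))$ and pass to a limit. We obtain a tangent $(\Omega'',G'')$ and a function $\ell''=\ell+\text{const}$ such that
$$\Omega''\subset H:=\{\ell''>0\},\qquad G''\le a\ell''\ \text{ in }H,\qquad G''(e_m)=a\ell''(e_m)>0 .$$

The contact set $\{z\in H:G''=a\ell''\}$ is closed in $H$. It lies in $\Omega''$, where $a\ell''-G''$ is a smooth nonnegative solution of the constant coefficient adjoint equation. By Bony's maximum principle [Bo], zeros of such a solution propagate in the $x$-directions and forward along $-Y$. So the contact set is invariant under these motions for as long as they stay in $H$.

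It therefore contains every point of $H$ with $(y,t)$ in the nonempty open set $\{(-t\xi,t):t>0,\ \ell''(\xi)>0\}$. Over this set, $\Omega''=H$ and $G''=a\ell''_+$. The excess vanishes on any small boundary ball there. ∎

### 4.5 Proof that (d) implies (a)

We use dyadic cubes on $\Sigma$ [Ch]. They are labelled so that a cube $Q$ of generation $j$ has a centre $q_Q$ and a radius $r_Q=2^{-j}$ with
$$\Delta(q_Q,cr_Q)\subset Q\subset\Delta(q_Q,\lambda r_Q).$$
Write $B_Q=B(q_Q,r_Q)$, and write $\alpha_Q,\beta_Q,e_Q$ for the values at $(q_Q,r_Q)$.

The numbers $\alpha,\beta,e$ of a ball are bounded by a constant times those of any containing ball of comparable radius. So the Carleson condition on $\beta$ is equivalent to
$$\sum_{Q\subset Q_0}\beta_Q^2\,\sigma(Q)\le C\sigma(Q_0)\quad\text{for all cubes }Q_0, \tag{4.8}$$
and likewise for $\alpha$. It suffices to prove (4.8) using only generations divisible by a fixed integer.

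**Step 1: a set of controlled density.** Fix $Q_0$ and scale so that $r_{Q_0}=1$. By (2.1), there is a pole $P=q_{Q_0}+c\,e_m$ such that $\mu=\omega^P$ has $\mu(Q_0)\ge1/2$. Let $G$ be given by Lemma 2.2.

Let $E$ be the set of $q\in Q_0$ such that

- $\mu(B(q,r))\le N_0r^n$ for all $r>0$, and
- $\mu(Q)\ge\sigma(Q)/N_0$ for all cubes with $q\in Q\subset Q_0$.

The first condition fails on a set of $\sigma$-measure at most $C/N_0$. By (d), that set has $\mu$-measure at most $CN_0^{-\theta}$. The second fails on a set of $\mu$-measure at most $C/N_0$. Fix $N_0$ so large that $\mu(E)\ge1/4$. Using (d) again,
$$\sigma(E)\ge c\,\sigma(Q_0). \tag{4.9}$$

Suppose $Q\subset Q_0$ meets $E$ and $r_Q<\delta(P)/4$. Normalizing $(\Omega,A,G/r_Q,\mu/r_Q^n)$ on $B_Q$ gives a configuration, with $N=CN_0$ independent of $Q$ and $Q_0$.

Take $\tau$ and $\epsilon_0$ from Lemma 4.3 for this $N$. From now on we use only cubes whose radius is an integer power of $\tau$. Let $\mathcal T$ be the family of such cubes $Q\subset Q_0$ that meet $E$ and have $r_Q<\delta(P)/4$.

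**Step 2: the errors are square summable.** For $Q\in\mathcal T$, let $\eta_Q$ be the least $\eta$ for which its configuration is $\eta$-balanced. We claim that
$$\sum_{Q\in\mathcal T}\eta_Q^2\,r_Q^n\le C. \tag{4.10}$$

By (d), $\mu\ll\sigma$. Make a dyadic Calderón–Zygmund decomposition at height $N_1$:
$$\mu=k\sigma+\sum_Rb_R .$$
Here $0\le k\le CN_1$ and $\int k\,d\sigma=1$. The cubes $R$ are disjoint and satisfy $\mu(R)>N_1\sigma(R)$. Each $b_R$ is carried by $R$, has integral zero, and has total variation at most $2\mu(R)$.

If $R$ meets $B_Q$ for some $Q\in\mathcal T$ with $r_Q\le r_R$, then $\mu(R)\le CN_0\sigma(R)$, because $Q$ meets $E$. Choose $N_1$ so large that this is impossible.

For $Q\in\mathcal T$ define
$$\gamma_Q=\sup_f\ r_Q^{-n}\Big|\int fk\,d\sigma\Big|,\qquad \gamma_Q'=r_Q^{-n-1}\sum_{R\cap B_Q\ne\emptyset}r_R\,\mu(R).$$
The supremum is over $f$ supported in $B_Q$ with $\int f\,d\sigma=0$ and $[f]^2\le r_Q^{n-1}$. After normalization, the last condition reads $[f]\le1$. Since $|\int f\,db_R|\le Cr_R\mu(R)\operatorname{Lip}f$, we have
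$$\eta_Q^2\le\alpha_Q^2+\gamma_Q^2+C\gamma_Q'.$$
The DKP condition controls the terms $\alpha_Q^2$. For the last terms,
$$\sum_Q\gamma_Q'r_Q^n\le C\sum_R\mu(R)\sum_{2^{-j}>r_R}2^jr_R\le C .$$

For the terms $\gamma_Q^2$, restrict to finitely many cubes, and choose admissible $f_Q$ with $\int f_Qk\,d\sigma\ge\gamma_Qr_Q^n/2$. Note that $\|f_Q\|_2^2\le Cr_Q^n$. Put
$$F_j=\sum_{r_Q=2^{-j}}\gamma_Qf_Q,\qquad S_j=\sum_{r_Q=2^{-j}}\gamma_Q^2r_Q^n .$$
Bounded overlap gives $[F_j]^2\le C2^jS_j$. For $i\ge j$, the mean zero property of the $f_Q$ gives
$$\Big|\int F_iF_j\,d\sigma\Big|\le CS_i^{1/2}\Big(\sum_{r_Q=2^{-i}}\inf_c\int_{B_Q}|F_j-c|^2d\sigma\Big)^{1/2}\le CS_i^{1/2}\,2^{-i/2}[F_j].$$
This is at most $C2^{(j-i)/2}(S_iS_j)^{1/2}$. Hence $\|\sum F_j\|_2^2\le C\sum S_j$, and
$$\sum S_j\le2\int k\sum F_j\,d\sigma\le C\|k\|_2\Big(\sum S_j\Big)^{1/2}.$$
Since $\|k\|_2\le C$, this proves (4.10).

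**Step 3: most cubes are flat.** Call a cube *flat* if $e_Q\le\epsilon_0$. Call $Q\in\mathcal T$ *bad* if $\eta_Q>\eta_*$. If $\eta_*\le\epsilon_0^2$ is small enough, every $Q\in\mathcal T$ that is not bad has two properties:

1. If $Q$ is flat, then all its children are flat.
2. $Q$ contains a flat cube $Q'$ with $r_{Q'}\ge cr_Q$.

Property 1 is Lemma 4.3. For property 2, apply Lemma 4.4 with $s$ so small that $\Delta(q_Q,sr_Q)\subset Q$. It gives $q\in Q$ and $r\approx r_Q$ with $e(q,r)\le\epsilon$. Let $Q'\ni q$ be the largest cube with $r_{Q'}\le r/2$. Then $B_{Q'}\subset B(q,r)$, so $e_{Q'}\le C_\tau\epsilon\le\epsilon_0$ for a suitable $\epsilon$.

By (4.10), $\sum_{Q\text{ bad}}\sigma(Q)\le C$. We claim that also
$$\sum_{Q\in\mathcal T\text{ not flat}}\sigma(Q)\le C. \tag{4.11}$$

Let $Q\in\mathcal T$ be neither flat nor bad. Descend from $Q$ towards the cube $Q'$ of property 2. Let $Q^*$ be the first cube on the way that is flat or lies outside $\mathcal T$. Then $\sigma(Q)\le C\sigma(Q^*)$, and each $Q^*$ arises from boundedly many $Q$. The parent of $Q^*$ is a non-flat cube of $\mathcal T$.

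The distinct cubes $Q^*\notin\mathcal T$ are pairwise disjoint. The cubes $Q^*\in\mathcal T$ are flat. If one of them is a proper descendant of another, property 1 shows that the chain between them, including the larger and excluding the smaller, contains a bad cube. Summing over distinct cubes,
$$\sum_{Q^*\in\mathcal T}1_{Q^*}\le1_{Q_0}+\sum_{Q\text{ bad}}1_Q .$$
Integration proves (4.11).

**Step 4: summation.** Let $Q'\in\mathcal T$ be a child of $Q\in\mathcal T$. If $\max(e_Q,\eta_Q/\epsilon_0)\le\epsilon_0$, apply Lemma 4.3 with $\epsilon$ equal to this maximum, or with $\epsilon\downarrow0$ if it vanishes. Otherwise use $e_{Q'}\le C$. In both cases
$$e_{Q'}^2\le\tfrac14e_Q^2+C\eta_Q^2+C\,1_{\{Q\text{ not flat}\}}.$$
Multiply by $\sigma(Q')$, sum over finitely many generations, and absorb the first term. By (4.10) and (4.11), $\sum_{\mathcal T}e_Q^2\sigma(Q)\le C$.

Lemma 4.2 gives $\beta_Q\le Ce_Q$ on $\mathcal T$. Only boundedly many top generations were excluded from $\mathcal T$. Therefore
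$$\sum_{Q\subset Q_0,\ Q\cap E\ne\emptyset}\beta_Q^2\,\sigma(Q)\le C\sigma(Q_0).$$
By (4.9), the maximal subcubes of $Q_0$ that miss $E$ have total measure at most $(1-c)\sigma(Q_0)$. Repeat the argument in each of them and sum the geometric series. This proves (4.8) and completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Delete $y$ throughout Sections 2–4. Then $\mathbb G=\mathbb R^m\times\mathbb R$ is abelian, $Y=-\partial_t$, and $n=m+1$. Condition (1.1) becomes the $\mathrm{Lip}(1,1/2)$ condition. The terms containing $\partial_{y_i}$ disappear, and the open sets of $(y,t)$ in Proposition 3.2 and Lemma 4.4 become time intervals.

Statements (K1)–(K3) are now the classical estimates of Nash and Moser, which do not require symmetry. For nonsymmetric $A$, replace $A$ by $A^{\mathsf T}$ in $L^*$, in Lemma 3.1, in the term $gA\nabla\Xi^2$ of Proposition 3.2, and throughout Section 4. Those arguments use only boundedness and ellipticity of the matrix, and $A^{\mathsf T}$ has the same $\alpha$-numbers as $A$. Nothing else changes. ∎

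## 6. Proof of Theorem 3

Here $L=\partial_x^2+x\partial_y-\partial_t$, $n=5$ and $\psi(y)=-M_0y_+^{1/3}$.

**The boundary is Lipschitz and regular.** For two boundary points put
$$r=|\tilde t-t|^{1/2}+|\tilde y-y+(\tilde t-t)\psi(y)|^{1/3}.$$
Then $|\tilde y-y|\le r^3+M_0r^2|y|^{1/3}$. Use Hölder continuity of $\psi$ if $|y|\le Cr^3$, and the mean value theorem otherwise. This gives
$$|\psi(\tilde y)-\psi(y)|\le C\min\{r,\ r^2|y|^{-1/3}\}.$$
So (1.1) holds, and $\beta(q,r)\le C\min\{1,r|y_q|^{-1/3}\}$. Hence
$$\int_0^R\beta(q,r)^2\,\frac{dr}r\le C+C\log_+\big(R^3/|y_q|\big).$$
The right side has integral at most $CR^5$ over any surface ball of radius $R$.

**A singular subsolution.** Consider the operators
$$\mathcal H_\nu=-\partial_s^2+\frac{s^4}{36}+\frac{\nu-1}3\,s\qquad\text{on }\mathbb R .$$
The function $\phi_0=se^{s^3/18}$ solves $\mathcal H_3\phi_0=0$. Thus $\phi_01_{\{s<0\}}$ lies in the form domain and has zero energy. It has a corner at $0$, so it is not a weak solution. Therefore the quadratic form of $\mathcal H_3$ takes negative values.

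By continuity and density, there are $\nu\in(2,3)$ and $M_0$ such that $\mathcal H_\nu$ has a negative first Dirichlet eigenvalue $-c_1$ on $(-M_0,M_0)$. This fixes $M_0$. Let $\phi>0$ be the eigenfunction. On the horn $\{y>0,\ |x|<M_0y^{1/3}\}\subset\Omega$ define
$$W=y^{-\nu/3}e^{s^3/18}\phi(s),\qquad s=xy^{-1/3}.$$
A direct computation gives
$$LW=-y^{-(\nu+2)/3}e^{s^3/18}\,\mathcal H_\nu\phi=c_1y^{-2/3}W .$$

Let $\chi(t)=(1-t^2)_+^2$ and $\Phi=\chi W-\Lambda$. Where $\Phi>0$ we have $y^{-\nu/3}\ge c\Lambda/\chi$, and hence
$$y^{-2/3}\chi\ge c\Lambda^{2/\nu}\chi^{1-2/\nu}\ge c\Lambda^{2/\nu}\chi^{1/2}.$$
Since $|\chi'|\le4\chi^{1/2}$, for large $\Lambda$ we have $L\Phi\ge0$ on the bounded set $\{\Phi>0\}$. Fix a point $z_0$ of this set with time coordinate $0$.

**A lower bound.** Let $E_r=\Sigma\cap\{|y|<C_2r^3,\ |t|<2\}$, with $r$ small. On the closure of $\{\Phi>0\}$, at points with $y=r^3$, we have $\Phi\le Cr^{-\nu}$. At those points $\omega^z(E_r)\ge1/2$ by (2.1), provided $C_2$ is large.

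The maximum principle on $\{\Phi>0,\ y>r^3\}$ gives $\omega^{z_0}(E_r)\ge cr^\nu$. If $y_P<0<t_P$, all points near $z_0$ are reachable from $P$, by drifting with a suitable positive velocity. By (K3),
$$\omega^P(E_r)\ge c_Pr^\nu. \tag{6.1}$$

**An upper bound.** The kernel $K(x,s)=c\,xs^{-4/3}e^{-x^3/(9s)}$, for $x,s>0$, solves $K_{xx}=xK_s$. For the right $c$ it is an approximate identity in $s$ as $x\downarrow0$.

For $f\in C_c((-\infty,0))$, the solution in $\Omega$ with data $f(y)$ is therefore $\int_0^\infty f(y+s)K(x,s)\,ds$ for $y<0$, and $0$ for $y\ge0$. Since $K(x_P,\cdot)$ is bounded,
$$\omega^P(\Sigma\cap\{-r^3<y<0\})\le C_Pr^3. \tag{6.2}$$

**Conclusion.** Consider the surface balls of radius $r/2$ centred at $(0,-r^3/2,ir^2)$, for integers $|i|\le2r^{-2}$. They are disjoint and lie in the set appearing in (6.2). Their dilates by a fixed factor cover $E_r$.

If $\omega^P$ were doubling on $\Delta(0,2)$, then (6.1) and (6.2) would give $r^\nu\le Cr^3$ for all small $r$. This is false because $\nu<3$. Finally, both $\Omega$ and the set of poles considered are invariant under dilations. So doubling fails in every neighbourhood of the origin. ∎
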